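\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\e}{\mathbb{E}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\bS}{\bar{\Sigma}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title{The Ghirlanda-Guerra identities for a single function: invariance and ultrametricity.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Panchenko's invariance principle and ultrametricity theorem do not require the Ghirlanda-Guerra identities for all functions of the overlap. The identities for one function $\xi(x)=\sum_j\beta_j^2x^j$ are enough, provided that $\xi$ has at least two terms, and for every monomial there is a counterexample. The overlap distribution in the invariance principle is then replaced by a distribution attached to each replica. As an application, we prove that every mixed $p$-spin model with Ising spins, even or odd, is asymptotically ultrametric at all temperatures without any perturbation. If $\xi$ has at least two terms, this holds uniformly over all reference measures on the unit ball.
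\end{abstract}

\section{Introduction and main results.}

In \cite{P11}, Panchenko rewrote the Ghirlanda-Guerra identities \cite{GG} as an invariance of the asymptotic Gibbs measure under a large family of changes of density, and in \cite{P13} he used this invariance to prove the Parisi ultrametricity conjecture. Both results assume the identities for all functions of the overlap. The usual derivation gives them only for the powers of the overlap present in the Hamiltonian \cite{Pmixed}, so these results apply to generic or perturbed models. In this paper we will show that a single function suffices, and we will determine which mixtures of powers can serve as this function.

Let $G$ be a random probability measure on the unit ball of a separable Hilbert space $H$. The replicas $(\sigma^l)_{l\geq1}$ are i.i.d.\ from $G$, the average over them is $\la\cdot\ra$, and $\e$ is the expectation over all remaining randomness. We write $R_{l,l'}=\sigma^l\cdot\sigma^{l'}$ and $R^n=(R_{l,l'})_{l<l'\leq n}$. The Ghirlanda-Guerra identities \emph{for a function $\psi$} state that, for all $n\geq2$ and all bounded measurable $f=f(R^n)$,
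\begin{equation}\label{GG}
\e\la f\psi(R_{1,n+1})\ra=\frac1n\,\e\la f\ra\,\e\la\psi(R_{1,2})\ra+\frac1n\sum_{l=2}^n\e\la f\psi(R_{1,l})\ra.
\end{equation}
Throughout the paper we fix
$$
\xi(x)=\sum_{j\geq1}\beta_j^2x^j,\qquad 0<\xi(1)<\infty.
$$
We call $G$ \emph{ultrametric} if, with probability one,
\begin{equation}\label{ultra}
|R_{2,3}|\geq\min(|R_{1,2}|,|R_{1,3}|)\quad\mbox{and}\quad R_{1,2}R_{1,3}R_{2,3}\geq0.
\end{equation}
Absolute values appear because an even $\xi$ does not distinguish $\sigma$ from $-\sigma$.

Suppose that each point $\sigma$ is assigned a probability measure $\mu_\sigma$ on $[0,1]$. Given bounded measurable functions $f_1,\ldots,f_n$, let
\begin{align*}
F(\sigma)&=\sum_{l\leq n}f_l(R^n,|\sigma\cdot\sigma^l|),\\
F_l(\sigma)&=F(\sigma)-f_l(R^n,|\sigma\cdot\sigma^l|)+\int f_l(R^n,x)\,d\mu_{\sigma^l}(x).
\end{align*}
Our main result is the following.

\begin{theorem}\label{Th1}
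Suppose that $\xi$ is not a monomial and that (\ref{GG}) holds for $\psi=\xi$. Then $G$ is ultrametric and, if $\xi$ is not even, $R_{1,2}\geq0$ almost surely. Moreover, on an extension of the probability space there is a random measurable family $(\mu_\sigma)$ such that, for all $n$, $f_1,\ldots,f_n$ and bounded measurable $\Phi=\Phi(R^n)$,
\begin{equation}\label{main}
\e\la\Phi\ra=\e\Bigl\la\frac{\Phi\exp\sum_{l\leq n}F_l(\sigma^l)}{\la\exp F(\sigma)\ra_-^n}\Bigr\ra,
\end{equation}
where $\la\cdot\ra_-$ averages in $\sigma$ only.
\end{theorem}

\noindent
The mean of $\mu_{\sigma^1}$ is the law $\mu$ of $|R_{1,2}|$. If (\ref{GG}) holds for all $\psi$, then we will see that $\mu_\sigma=\mu$, and (\ref{main}) becomes Theorem 1 of \cite{P11}. The proof does not use \cite{P13}, so it also gives a new proof of that result. Theorem \ref{Th1} is sharp in two respects.

\begin{theorem}\label{Th2}
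(a) For every $p\geq1$ there is a random measure on the unit sphere which satisfies (\ref{GG}) for $\psi(x)=x^p$ and is not ultrametric.

(b) For every $\xi$ there is a random measure which satisfies (\ref{GG}) for $\psi=\xi$ and for which (\ref{main}) fails with $\mu_\sigma=\mu$.
\end{theorem}

Theorem \ref{Th1} will be deduced from a result on stochastic stability \cite{AC}, which also explains what goes wrong for monomials. We now allow each point to carry a bounded real label $w(\sigma)$; formally, $G$ is a measure on the product of the ball and a bounded interval. Let $g$ be an independent centered Gaussian process with covariance $\xi(\sigma\cdot\sigma')$. We call $G$ \emph{stable} if the joint law of the overlaps and labels of the replicas is unchanged when $G$ is replaced by the probability measure proportional to
\begin{equation}\label{tilt}
\exp\Bigl(g(\sigma)-\frac12\xi(\|\sigma\|^2)-w(\sigma)\Bigr)\,dG(\sigma).
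\end{equation}
Let $\Sigma\subseteq H$ be the support of $G$ and let $\bS$ be its weak closure. Consider the condition
\begin{equation}\label{NP}
\mbox{if $y$ and $\lambda y$ are nonzero points of $\bS$, then $\lambda=\pm1$.}
\end{equation}

\begin{theorem}\label{Th3}
Let $G$ be stable. If $\xi$ is not a monomial, then all the conclusions of Theorem \ref{Th1} hold. If $\xi$ is a monomial of degree at least two, then they hold if and only if (\ref{NP}) holds almost surely.
\end{theorem}

\noindent
Arguin and Aizenman \cite{AA} derived ultrametricity from stability under infinitely many powers of the overlap, assuming that the overlap takes finitely many values. Arguin and Chatterjee (Conjecture 1 in \cite{ACh}) conjectured ultrametricity for all measures that are stable under the first power and infinitely many others, and they noted that a single field is not always enough. Changes of density can be composed, so Theorem \ref{Th3} gives ultrametricity from any two powers.

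The labels make the following application possible, because with them stability holds at every temperature. Given a probability measure $\nu$ on the unit ball of $\ell^2$ and $c>1$, let $\Ham$ be a centered Gaussian process with covariance $c\,\xi(\sigma\cdot\sigma')$, and let $\la\cdot\ra_{c,\nu}$ be the average for the Gibbs measure proportional to $e^{\Ham}d\nu$. Put
$$
U=\bigl(\min(|R_{1,2}|,|R_{1,3}|)-|R_{2,3}|\bigr)_++(R_{1,2}R_{1,3}R_{2,3})_-+(R_{1,2})_-\,I(\xi\mbox{ is not even}),
$$
where $x_\pm=\max(\pm x,0)$.

\begin{theorem}\label{Th4}
(a) If $\xi$ is not a monomial, then $\lim_{c\to\infty}\sup_\nu\e\la U\ra_{c,\nu}=0$.

(b) For every $\xi$ and $h_0\in\Reals$, the Gibbs measure on $\{-1,1\}^N$ proportional to $\exp(\Ham(\sigma)+h_0\sum_i\sigma_i)$, where $\Ham$ has covariance $N\xi(R_{1,2})$ and $R_{1,2}=N^{-1}\sum_i\sigma^1_i\sigma^2_i$, satisfies $\lim_{N\to\infty}\e\la U\ra=0$.
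\end{theorem}

\noindent
There is no perturbation here and no averaging over parameters. Part (a) covers spherical models, arbitrary spin distributions and constraints, and the addition of any independent Hamiltonian. It fails for monomials.

The closest earlier result is due to Aronow and Lopatto \cite{AL}, who proved the full Ghirlanda-Guerra identities and ultrametricity for unperturbed mixed \emph{even} $p$-spin Ising models, including the Sherrington-Kirkpatrick model. Their proof uses interpolation bounds and the Parisi formula, and it also identifies the limiting overlap distribution with the Parisi measure. We do not obtain this identification, nor a rate of convergence. On the other hand, our argument uses no information about the free energy, and it allows odd interactions and arbitrary reference measures.

The proof runs the map (\ref{tilt}) from the infinite past and attaches to each finite set of replicas the long time average of the past Gaussian fields. This is a vector valued form of the past velocity of \cite{AA,Arg}, defined on a subspace modelled on the algebraic closure of model theory. Comparing two of its homogeneous components gives the key relation, Lemma \ref{Lkey}. Two components of a Hamiltonian were compared in a similar spirit by Chen and Panchenko \cite{CP} in their work on chaos, and Bolthausen and Kistler \cite{BK} showed for nonhierarchical random energy models that interactions which couple the coordinates produce ultrametricity. Section \ref{Sec2} contains the probabilistic part of the proof, Section \ref{Sec3} the geometric part, and Section \ref{Sec4} the proofs of Theorems \ref{Th4} and \ref{Th2}.

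\section{Invariance principles.}\label{Sec2}

We will use the standard fact that the overlaps $(R_{l,l'})_{l\neq l'}$ determine the norms $\|\sigma^l\|$, and therefore determine $G$ and the replicas up to an isometry (see Chapter 1 of \cite{Pbook}).

\begin{lemma}\label{Lstab}
If (\ref{GG}) holds for $\psi=\xi$, then $G$ is stable with $w=0$.
\end{lemma}

\pf{Proof.}
Let $\kappa=\e\la\xi(R_{1,2})\ra$ and let $G^{t,\sigma}$ be proportional to $e^{t\xi(\sigma\cdot\sigma')}dG(\sigma')$. For every measurable $\Psi(G,\sigma)\geq0$ that is invariant under isometries,
\begin{equation}\label{one}
\e\la\Psi(G,\sigma)\ra=\e\Bigl\la\frac{\Psi(G^{t,\sigma},\sigma)\,e^{t\kappa}}{\int e^{t\xi(\sigma\cdot\sigma')}dG(\sigma')}\Bigr\ra.
\end{equation}
Indeed, if $\Psi(G,\sigma^1)$ is the average of $f(R^n)$ over $\sigma^2,\ldots,\sigma^n$, this is Theorem 1 of \cite{P11} with $f_1=t\xi$ and $f_2=\ldots=f_n=0$, whose proof in this case uses (\ref{GG}) only for $\psi=\xi$. The general case follows by a monotone class argument. Conversely, differentiating (\ref{one}) at $t=0$ gives (\ref{GG}) for $\psi=\xi$.

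Let $G^{(s)}$ be proportional to $\exp(\sqrt s\,g(\sigma)-s\xi(\|\sigma\|^2)/2)\,dG(\sigma)$. Apply (\ref{one}) to the function $\e_g[\Psi(G^{(s)},\sigma)\,(dG^{(s)}/dG)(\sigma)]$. Since the two changes of density commute, the result is (\ref{one}) for $G^{(s)}$. Hence $G^{(s)}$ satisfies (\ref{GG}) for $\psi=\xi$, with the same $\kappa$. By Gaussian integration by parts, with $\xi_{l,l'}=\xi(R_{l,l'})$,
$$
\frac{d}{ds}\e\la f\ra_s=\e\Bigl\la f\Bigl(\sum_{l<l'\leq n}\xi_{l,l'}-n\sum_{l\leq n}\xi_{l,n+1}+\frac{n(n+1)}2\xi_{n+1,n+2}\Bigr)\Bigr\ra_s.
$$
This vanishes by (\ref{GG}), applied first to $\xi_{n+1,n+2}$ and then to each $\xi_{l,n+1}$.
\qed

\medskip\noindent\textbf{The past of a stable measure.}
From now on $G$ is stable. Let $\FF$ be the orthogonal sum of the symmetric tensor powers of $H$ of those degrees $j$ for which $\beta_j\neq0$. Let $\phi(\sigma)=(\beta_j\sigma^{\otimes j})_j\in\FF$, so that $\phi(\sigma)\cdot\phi(\sigma')=\xi(\sigma\cdot\sigma')$. We identify $h\in\FF$ with the function $h(\eta)=h\cdot\phi(\eta)$, which is weakly continuous on the unit ball. If $h$ has finitely many nonzero components, we call it a polynomial. An orthogonal projection $P$ on $H$ acts on $\FF$ as the orthogonal projection $(Ph)(\eta)=h(P\eta)$. We realize $g(\sigma)$ as $g(\phi(\sigma))$ for an isonormal Gaussian process $g$ on $\FF$.

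Normalize $G$ by writing it in the basis of the closed span of $\Sigma$ obtained by applying the Gram-Schmidt procedure to an infinite sample. The normalized measure is a function of the overlaps and labels of the sample. Therefore, applying (\ref{tilt}) and normalizing with a fresh sample is a Markov kernel which preserves its law. Take a stationary chain with this kernel, running from time $-\infty$ to time $0$, and use the normalizing isometries to transport everything into one space $H$. Let $G_T$ be the measure at time $-T$, with $G_0=G$, and let $g_T$ be the field that turns $G_T$ into $G_{T-1}$. Then, for $S<T$,
\begin{equation}\label{past}
\frac{dG_S}{dG_T}(\sigma)\ \propto\ \exp\sum_{S<t\leq T}\Bigl(g_t(\sigma)-\frac12\xi(\|\sigma\|^2)-w(\sigma)\Bigr).
\end{equation}
All these measures are equivalent, and their common support $\Sigma$ spans $H$.

Each time $-T$ comes with its own orthonormal basis of $H$, which we call the $T$th basis. Let $\F_T$ be generated by the history of the chain up to the moment when $G_T$ has been normalized. The matrices relating the $T$th basis to the earlier ones are $\F_T$-measurable. By rotational invariance, the fields $g_1,\ldots,g_T$ written in the $T$th basis are i.i.d.\ and independent of $\F_T$.

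The replicas are sampled from $G_0$. For a finite set $I$ of indices, let $\F_T^I$ be generated by $\F_T$ and by the labels and the coordinates in the $T$th basis of $(\sigma^l)_{l\in I}$. These $\sigma$-algebras decrease in $T$. A random vector, tensor, operator or set is \emph{$(T,I)$-measurable} if its description in the $T$th basis is $\F_T^I$-measurable, and it is \emph{$I$-ancient} if this holds for all $T$. Let $\e_T^I$ be the conditional expectation given $\F_T^I$, applied to the coordinates in the $T$th basis. On square integrable random elements of $\FF$ these are orthogonal projections onto decreasing subspaces, so they converge strongly to the projection $\e^I$ onto the $I$-ancient elements.

The $I$-ancient positive operators on $H$ with trace at most one are closed under countable convex combinations. Hence there is one of them, $\Lambda_I$, such that the closure $H_I$ of its range almost surely contains the range of any other. Let $P_I$ be the projection onto $H_I$. Clearly, $\sigma^l\in H_I$ for $l\in I$, and $H_I\subseteq H_J$ for $I\subseteq J$. Every $I$-ancient element of $H$ or $\FF$ is fixed by $P_I$, as one sees by contracting each of its components with itself in all indices but one.

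We will also need a random point $a$ which, conditionally on everything else, is centered Gaussian with covariance $\Lambda_J$ for some $J\subseteq I$. Its law has full support in $H_J$. Adding its coordinates to $\F_T^I$ defines $(I,a)$-ancient objects. Averaging the above contractions over $a$ shows that $(I,a)$-ancient elements are also fixed by $P_I$. Given $\F_T^I$, the point $a$ is independent of everything else.

Finally, let
\begin{equation}\label{defV}
Y_I=\sum_{l\in I}\phi(\sigma^l)-|I|\la\phi\ra,\qquad V_I=\e^IY_I,\qquad \Delta_{l|I}=V_{I\cup\{l\}}-V_I.
\end{equation}
These are bounded elements of $\FF$. We abbreviate $\{l\}$ to $l$, $\{l,m\}$ to $lm$, and so on.

\begin{lemma}\label{LV}
(a) If $I\subseteq J$, then $P_IV_J=V_I$.

(b) Let $l\notin I$, let $B$ be an $(I,a)$-ancient set of points, and let $X=X(\sigma^l)$ be a bounded $(I\cup\{l\},a)$-ancient element of $\FF$. Write $\Delta_{l|I}=\Delta(\sigma^l)$. Denote by $\la\cdot\ra_{S,B}$ the average over independent $\sigma,\sigma'$ from $G_S(\,\cdot\,|B)$, defined as zero if $G(B)=0$. Then
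\begin{equation}\label{rep}
\lim_{S\to\infty}\e\bigl\la X(\sigma)\cdot\Delta(\sigma)-X(\sigma)\cdot(\phi(\sigma)-\phi(\sigma'))\bigr\ra_{S,B}=0.
\end{equation}
\end{lemma}

\pf{Proof.}
Let $Q$ be an $I$-ancient projection on $\FF$ of bounded rank, and put
$$
\gamma_{S,T}=\frac1{T-S}\sum_{S<t\leq T}Qg_t.
$$
Given $\F_T^I$, the law of $(g_1,\ldots,g_T)$ has a density with respect to the Gaussian law, proportional to $\prod_{l\in I}(dG_0/dG_T)(\sigma^l)$. By (\ref{past}), this density depends only on $g_1+\ldots+g_T$, and the gradient of its logarithm is the bounded vector $Y_I$. Therefore, $\gamma_{0,T}$ is square integrable, and integration by parts gives $\e_T^I\gamma_{0,T}=Q\,\e_T^IY_I$.

Under the Gaussian law, $\gamma_{0,S}-\gamma_{0,T}$ is independent of the sum of the fields. Its law is thus unaffected by the density, and its conditional mean square is $\mathrm{rank}(Q)(1/S-1/T)$. Hence $\gamma_{0,T}$ converges in $L^2$. For each $S$ the limit is also the limit of the $(S,I)$-measurable vectors $\gamma_{S,T}$, so it is $I$-ancient. Applying $\e^I$ identifies it:
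\begin{equation}\label{vel}
\lim_{T\to\infty}\gamma_{S,T}=QV_I.
\end{equation}
Since $Q$ is also $J$-ancient, $QV_I=QV_J$. The spectral projections of $\Lambda_I$ and their tensor powers provide such projections $Q$ increasing to $P_I$, and (a) follows.

To prove (b), let $Q$ be $(I\cup\{l\})$-ancient and, on the event $G(B)>0$, replace $\sigma^l$ by $\sigma$ sampled from $G_S(\,\cdot\,|B)$. The new law is absolutely continuous with respect to the old one. Condition on $\F_T^{I\cup\{l\}}$, on $a$ and on $g_1,\ldots,g_S$. The density of $(g_{S+1},\ldots,g_T)$ is again a function of their sum, now with logarithmic gradient $Y_I+\phi(\sigma)-\la\phi(\sigma')\ra_{S,B}$. As above, $\gamma_{S,T}$ converges in $L^2$ under the new law, and by absolute continuity and (\ref{vel}) the limit is $QV_{I\cup\{l\}}$. Integrating by parts, letting $T\to\infty$ and then letting $Q$ increase to $P_{I\cup\{l\}}$, we get
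$$
\e\la X\cdot V_{I\cup\{l\}}\ra_{S,B}=\e\bigl[\la X\ra_{S,B}\cdot Y_I\bigr]+\e\la X(\sigma)\cdot(\phi(\sigma)-\phi(\sigma'))\ra_{S,B}.
$$
In the $S$th basis, $\la X\ra_{S,B}$ is measurable with respect to $\F_S^I$ and $a$. We can therefore replace $Y_I$ by $\e_S^IY_I$, which converges to $V_I$ in $L^2$.
\qed

\begin{lemma}\label{Lbasic}
With probability one, the following hold.

(a) The vector $\phi(\sigma^l)-V_l$ lies in the closed convex hull of $\phi(\Sigma)$. In particular, $V_l\cdot h\geq h(\sigma^l)-\sup_\Sigma h$ for all $h\in\FF$.

(b) If $h\in\FF$ is orthogonal to all $V_l$, then $h$ is constant on $\bS$.

(c) $P_l\bS\subseteq\bS$ for all $l$.
\end{lemma}

\pf{Proof.}
The closed convex hull of $\phi(\Sigma)$ is ancient and contains $\la\phi\ra$, so it contains $\e^l\la\phi\ra$. This is (a).

We have $V_l=V(\sigma^l)$ for one random function $V$. The closed span of all $V_l$ is the closed span of the support of the image of $G$ under $V$. Here $G$ can be replaced by any $G_T$, so the projection $\Pi$ onto the orthogonal complement of this span is $\emptyset$-ancient. Then $\Pi\phi(\sigma^1)$ is $\{1\}$-ancient, and
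$$
0=\e\la\Pi\phi(\sigma^1)\cdot V_1\ra=\e\la\Pi\phi(\sigma^1)\cdot Y_1\ra=\frac12\,\e\la\|\Pi\phi(\sigma^1)-\Pi\phi(\sigma^2)\|^2\ra.
$$
Thus $\Pi\phi$ is constant on $\Sigma$, which gives (b).

For (c), let $a$ have covariance $\Lambda_l$, let $B=\{\sigma:\|P_l\sigma-a\|<\eps\}$, and consider the operators $\e_a\la(\sigma-P_l\sigma)^{\otimes2}\ra_{S,B}$. Any weak $L^2$ limit of them as $S\to\infty$ is an $\{l\}$-ancient positive operator of trace at most one that vanishes on $H_l$, so it is zero. Let $(e_i)$ be the basis at time $0$. It follows that, for almost every $a$ with $G(B)>0$ and for all $k$,
$$
\inf_{\sigma\in\Sigma\cap B}\ \sum_{i\leq k}((\sigma-P_l\sigma)\cdot e_i)^2=0.
$$
Given $\eta\in\Sigma$, we can choose such an $a$ within distance $\eps$ of $P_l\eta$. Letting $\eps\to0$ along a sequence and $k\to\infty$ shows that $P_l\eta\in\bS$. Weak continuity of $P_l$ finishes the proof.
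\qed

\begin{lemma}\label{Lfiber}
Let $l\notin I$. With probability one, $\Delta_{l|I}\cdot h=0$ for every polynomial $h\in\FF$ that is constant on the affine space $\{\eta\in H:P_I\eta=P_I\sigma^l\}$.
\end{lemma}

\pf{Proof.}
Let $X(\sigma^l)$ be the projection of $\Delta_{l|I}$ onto the space of such polynomials of degree at most $k$. Let $a$ have covariance $\Lambda_I$ and let
$$
B=\{\sigma:\|X(\sigma)\|^2>\eps,\ \|P_I\sigma-a\|<\delta\}.
$$
If $\sigma,\sigma'\in B$, then $\sigma'$ is within $2\delta$ of the affine space of $\sigma$. Hence $|X(\sigma)\cdot(\phi(\sigma)-\phi(\sigma'))|\leq C\delta$, where $C$ depends only on $k$, $|I|$ and $\xi$. On the other hand, $X(\sigma)\cdot\Delta(\sigma)=\|X(\sigma)\|^2>\eps$. For $\delta<\eps/C$, (\ref{rep}) forces $G(B)=0$ almost surely. Since $a$ has full support in $H_I$ and $\eps$ is arbitrary, $X=0$.
\qed

\medskip
For the rest of this section and in Section \ref{Sec3} we assume that either $\xi$ is not a monomial, or $\xi$ is a monomial of degree at least two and (\ref{NP}) holds almost surely. Let $p$ be the lowest degree in $\xi$. Let $p'$ be another degree in $\xi$ in the first case, and $p'=p$ in the second. Let $v_I$ be the component of $V_I$ of degree $p$, viewed as a function on $H$. The next lemma is the key step.

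\begin{lemma}\label{Lkey}
With probability one, for all $l\neq m$ and $y\in\bS\cap H_l$,
\begin{equation}\label{key}
v_l(y)=v_m(y)\quad\mbox{unless}\quad P_my=\pm P_m\sigma^l.
\end{equation}
\end{lemma}

\pf{Proof.}
It is enough to show that, for distinct $k,l,m$,
\begin{equation}\label{key2}
P_m\sigma^k\neq\pm P_m\sigma^l\quad\Longrightarrow\quad\Delta_{l|m}\cdot(\sigma^k\cdot\eta)^p=0,
\end{equation}
where $\eta$ is the variable of the polynomial. Indeed, the conclusion says that $v_{lm}(\sigma^k)=v_m(\sigma^k)$. The points $\sigma^k$ are weakly dense in $\bS$, the condition on the left is weakly open, and $v_{lm}=v_l$ on $H_l$ by Lemma \ref{LV}(a).

Let $m\in I$ and let $i,n\notin I$ be distinct. We will use the following observation:
\begin{equation}\label{obs}
\mbox{$\Delta_{i|I}\cdot h=0$ for every polynomial $h\in P_{mn}\FF$ constant on $\{P_m\eta=P_m\sigma^n\}$.}
\end{equation}
To see this, write
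$$
V_{I\cup\{i\}}\cdot h=V_{I\cup\{i,n\}}\cdot h=V_{I\cup\{n\}}\cdot h=V_I\cdot h.
$$
The first and last equalities hold by Lemma \ref{Lfiber}, and the middle one by Lemma \ref{LV}(a).

\smallskip\emph{Case 1: $p'>p$.} Choose $b\in H_m$ with $|b\cdot\sigma^k|\neq|b\cdot\sigma^l|$ and consider
$$
h_i(\eta)=\bigl((b\cdot\eta)^{p'-p}-(b\cdot\sigma^i)^{p'-p}\bigr)(\sigma^k\cdot\eta)^p,\qquad i=k,l.
$$
Both polynomials belong to $\FF$. We have $\Delta_{l|m}\cdot h_k=0$ by (\ref{obs}) and $\Delta_{l|m}\cdot h_l=0$ by Lemma \ref{Lfiber}. Subtracting gives (\ref{key2}).

\smallskip\emph{Case 2: $p'=p\geq2$.} Let $a$ have covariance $\Lambda_m$, fix $\delta>0$, and work on the event $2\delta<\|a\|<2$. Put
$$
B=\{\sigma:\|P_m\sigma-a\|<\delta\},\qquad B'=\{\sigma:\mathrm{dist}(a,\Reals P_m\sigma)>\delta\}.
$$
Let $Z$ be the closed span of $H_m$ and of all $H_{mn}$ with $\sigma^n\in B'$. As in the proof of Lemma \ref{Lbasic}(b), $Z$ is $(\{m\},a)$-ancient, and it does not change if finitely many $n$ are omitted. We claim that, for $m\in I$ and $k\notin I$,
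\begin{equation}\label{frozen}
\sigma^k\in B\quad\Longrightarrow\quad P_Z\Delta_{k|I}=0.
\end{equation}
If $\sigma^k\in B$ and $\sigma^n\in B'$, there is $b\in H_m$ with $b\cdot\sigma^n=0$ and $b\cdot\sigma^k=1$. For $z\in H_{mn}$, (\ref{obs}) shows that $\Delta_{k|I}$ is orthogonal to $(b\cdot\eta)^{p-1}(z\cdot\eta)$. By Lemma \ref{Lfiber}, it is also orthogonal to
$$
\bigl((a\cdot\eta)^{p-1}-(a\cdot\sigma^k)^{p-1}(b\cdot\eta)^{p-1}\bigr)(z\cdot\eta).
$$
Hence it is orthogonal to $(a\cdot\eta)^{p-1}(z\cdot\eta)$. The same is true for $z\in H_m$ by Lemma \ref{Lfiber}, and therefore for all $z\in Z$.

Let $\theta(\sigma)=(a\cdot\sigma)^{p-1}P_Z\sigma$ and $B_1=B\cap\{\sigma:\|P_Z\Delta(\sigma)\|^2>\eps\}$, where $\Delta(\sigma^k)=\Delta_{k|I}$. Take for $X(\sigma)$ the polynomial $\eta\mapsto\theta(\sigma)\cdot\theta(\eta)$. We have just shown that $X\cdot\Delta=0$ on $B$, so (\ref{rep}) gives
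$$
\e\la\|\theta(\sigma)-\theta(\sigma')\|^2\ra_{S,B_1}\to0.
$$
On $B$ we have $a\cdot\sigma\geq2\delta^2$ and $a\cdot\theta(\sigma)=(a\cdot\sigma)^p$, so $P_Z\sigma$ is a Lipschitz function of $\theta(\sigma)$. Thus $\e\la\|P_Z(\sigma-\sigma')\|\ra_{S,B_1}\to0$. A second application of (\ref{rep}), with $X=P_Z\Delta$, now gives $G(B_1)=0$. This proves (\ref{frozen}).

Suppose that $\sigma^k\in B$ and $\sigma^l\in B'$. Since $\sigma^l\in Z$, (\ref{frozen}) gives $\Delta_{k|m}\cdot(\sigma^l\cdot\eta)^p=0$. Next, $P_Z\sigma^k$ is $(\{m,k\},a)$-ancient, so it lies in $H_{mk}$. For $h=(P_Z\sigma^k\cdot\eta)^p$, (\ref{frozen}) and Lemma \ref{LV}(a) yield
$$
V_{ml}\cdot h=V_{mlk}\cdot h=V_{mk}\cdot h=V_m\cdot h.
$$
Because $H_{ml}\subseteq Z$, this means that $\Delta_{l|m}\cdot(\sigma^k\cdot\eta)^p=0$.

Varying $a$ and $\delta$, we conclude that both of these equalities hold whenever $P_m\sigma^k\notin\Reals P_m\sigma^l$. By (\ref{NP}) and Lemma \ref{Lbasic}(c), if $P_m\sigma^k\neq\pm P_m\sigma^l$, then one of these two vectors is not a multiple of the other. This proves (\ref{key2}).
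\qed

\section{Ultrametricity.}\label{Sec3}

We now fix a realization for which the above statements hold and the replicas are dense in $\Sigma$. Call a finite intersection $A$ of the spaces $H_l$ \emph{admissible}, and write $H_{l\wedge m}=H_l\cap H_m$, with projection $P_{l\wedge m}$, and similarly for three indices. We recall von Neumann's theorem: $(P_AP_B)^n\to P_{A\cap B}$ strongly for any closed subspaces $A$ and $B$. Together with Lemma \ref{Lbasic}(c), it shows that $P_A\bS\subseteq\bS$ for admissible $A$. The convergence also holds on $\FF$, and in particular
\begin{equation}\label{vN}
u=P_BP_Au\quad\Longrightarrow\quad u=P_{A\cap B}u\qquad\mbox{for }u\in\FF.
\end{equation}

Let $\K$ be the closed span of the tensors $y^{\otimes p}$, $y\in\bS$. It is preserved by admissible projections, it contains all $v_l$ by Lemma \ref{Lbasic}(a), and an element of $\K$ that vanishes on $\bS$ is zero. By Lemma \ref{LV}(a), $v_l=v_m$ on $H_{l\wedge m}$. Moreover, for admissible $A$ and $y\in\bS$,
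\begin{equation}\label{test}
v_k(y)=v_k(P_Ay)\mbox{ for all }k\quad\Longrightarrow\quad y\in A.
\end{equation}
Indeed, $u=y^{\otimes p}-(P_Ay)^{\otimes p}\in\K$ is then constant on $\bS$ by Lemma \ref{Lbasic}(b), and it vanishes on $P_A\bS$. Hence $u=0$ and $\|y\|=\|P_Ay\|$.

The next lemma disposes of the exceptional case in (\ref{key}).

\begin{lemma}\label{Lwalk}
Let $A,B$ be admissible, $b\in B$ and $u\in\K$. Suppose that $u(y)=0$ for every $y\in\bS\cap A$ such that $y\in B$ or $P_By\neq\pm b$. Then $P_BP_Au=0$.
\end{lemma}

\pf{Proof.}
Let $M=P_BP_AP_B$. We claim that, for some $n\geq0$, $u$ vanishes at $y=P_AM^nP_B\eta$ for all $\eta\in\bS$. Note that $y\in\bS\cap A$ and $P_By=M^{n+1}\eta$.

If $b\in A$, take $n=0$. If $M\eta=\pm b$, then $M(\eta\mp b)=0$. Hence $P_AP_B(\eta\mp b)=0$ and $y=\pm b\in B$.

If $b\notin A$, let $b'=b-P_{A\cap B}b\neq0$. Then $M^{n+1}b'\to0$, so for large $n$ we have $|M^{n+1}\eta\cdot b'|<\|b'\|^2=b\cdot b'$ for all $\|\eta\|\leq1$. Hence $P_By\neq\pm b$.

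The claim means that $M^nP_BP_Au=0$ in $\K$. The kernel of $M^{n+1}$ equals that of $P_AP_B$, which is orthogonal to the range of $P_BP_A$. Therefore, $P_BP_Au=0$.
\qed

\begin{lemma}\label{Lcomm}
The projections $P_l$ commute.
\end{lemma}

\pf{Proof.}
Let $k,l,m$ be distinct. By (\ref{key}), Lemma \ref{Lwalk} applies to $u=v_l-v_m$, $B=H_m$, $b=P_m\sigma^l$ and any admissible $A\subseteq H_l$. It gives
\begin{equation}\label{c1}
P_mP_Av_l=P_mP_Av_m.
\end{equation}
With $A=H_l$ we get $P_mv_l=P_mP_lv_m$ and, by symmetry, $P_lv_m=P_lP_mv_l$. By (\ref{vN}),
\begin{equation}\label{c2}
P_mv_l=P_lv_m=P_{l\wedge m}v_l.
\end{equation}
Now let $A=H_{l\wedge k}$ and $B=H_{l\wedge m}$. By (\ref{c2}), $u=v_l-P_Bv_l$ coincides with $v_l-v_m$ on $H_l$. By (\ref{key}), it vanishes at $y\in\bS\cap A$ unless $P_By=\pm P_B\sigma^l$, and it vanishes on $B$. Lemma \ref{Lwalk} gives $P_BP_Av_l=P_BP_AP_Bv_l$, and the same holds with $A$ and $B$ exchanged. By (\ref{vN}),
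$$
P_AP_Bv_l=P_BP_Av_l=P_{k\wedge l\wedge m}v_l.
$$
Combining this with (\ref{c1}) and (\ref{c2}),
$$
P_mP_lv_k=P_mP_Av_l=P_mP_Av_m=P_mP_AP_Bv_l=P_{k\wedge l\wedge m}v_l.
$$
The right hand side is fixed by $P_{l\wedge m}$, so $P_mP_lv_k=P_{l\wedge m}v_k$. For $k\in\{l,m\}$ this follows from (\ref{c2}). Thus, for $\eta\in\bS$, (\ref{test}) applies to $y=P_lP_m\eta$ and the space $H_{l\wedge m}$, and it gives $P_lP_m\eta=P_{l\wedge m}\eta$. It remains to recall that $\bS$ spans $H$.
\qed

\begin{lemma}\label{Lnest}
For $l\neq m$ and any $n$, either $H_{l\wedge m}\subseteq H_n$ or $P_n\sigma^l=\pm P_n\sigma^m\in H_{l\wedge m}$.
\end{lemma}

\pf{Proof.}
Let $D=H_{l\wedge m}$, and suppose first that $v_l=v_n$ on $\bS\cap D$. For $y\in\bS\cap D$ and any $k$, the point $P_ky$ is again in $\bS\cap D$, so
$$
v_k(y)=v_k(P_ky)=v_l(P_ky)=v_n(P_ky)=v_n(P_nP_ky)=v_k(P_ny).
$$
By (\ref{test}), $y\in H_n$. Since $\bS\cap D$ spans $D$, we get $D\subseteq H_n$.

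Otherwise, there is $y\in\bS\cap D$ with $v_l(y)=v_m(y)\neq v_n(y)$. By (\ref{key}), both $P_n\sigma^l$ and $P_n\sigma^m$ are equal to $\pm P_ny\in D$.
\qed

\begin{lemma}\label{Lrigid}
For all $l\neq m$ we have $P_m\sigma^l=\pm P_l\sigma^m$.
\end{lemma}

\pf{Proof.}
Let $D=H_{l\wedge m}$, $x=P_D\sigma^l=P_m\sigma^l$ and $z=P_D\sigma^m=P_l\sigma^m$, and suppose that $x\neq\pm z$. Call an index $n$ \emph{inner} if $D\subseteq H_n$ and \emph{outer} otherwise.

By Lemma \ref{Lnest}, $P_nx=\pm P_nz$ for outer $n$, and one sign works for all outer $n$. Indeed, suppose that $P_nx=P_nz\neq0$ and $P_{n'}x=-P_{n'}z\neq0$. Then $P_nP_{n'}x=0$. But Lemma \ref{Lnest}, applied to the pair $l,n$ and the index $n'$, shows that $P_nx\in H_{n'}$ or $P_{n'}x\in H_n$, which is a contradiction. Hence one of the nonzero vectors $x\mp z$, which we call $b$, is orthogonal to $H_n$ for all outer $n$.

For $h\in P_D\FF$, the number $V_n\cdot h$ has the same value $V(h)$ for all inner $n$. If $\sup_\Sigma h$ is approached along inner replicas, then $V(h)\geq0$ by Lemma \ref{Lbasic}(a). This has two consequences.

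(i) If there are no outer indices, then $V(h)=0$ for all $h\in P_D\FF$.

(ii) If $h\in P_D\FF$ vanishes at all outer replicas and $V(h)\neq0$, then at every inner replica $h$ is nonzero and has the sign of $V(h)$.

Let $h_*=(b\cdot\eta)^p$, and suppose first that $V(h_*)=0$. Then $h_*$ is orthogonal to all $V_n$, so it is constant on $\Sigma$. The constant is not zero, because $\Sigma$ spans $H$. Thus there are no outer indices. By (i) and Lemma \ref{Lbasic}(b), $(y\cdot\eta)^p$ is constant on $\Sigma$ for every $y\in D$, and so $x=\pm z$.

Suppose now that $V(h_*)\neq0$. By (ii), $b\cdot\eta\neq0$ at the inner replicas. For $y\in D$, the polynomial $h=(b\cdot\eta)^{p'-1}(y\cdot\eta)$ vanishes at the outer replicas, since $p'\geq2$. Apply (ii) to $h-th_*$, with $t$ tending to $V(h)/V(h_*)$ from either side. We find that $h/h_*$ is constant on the inner replicas. Comparing $\sigma^l$ with $\sigma^m$ for all $y\in D$ gives
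$$
(b\cdot x)^{p'-p-1}x=(b\cdot z)^{p'-p-1}z.
$$
So $x$ and $z$ are nonzero and proportional. If $p'>p$, the scalar product with $b$ gives $|b\cdot x|=|b\cdot z|$, and so $x=\pm z$. If $p'=p$, the same follows from (\ref{NP}). In all cases we have reached a contradiction.
\qed

\pf{Proof of Theorems \ref{Th1} and \ref{Th3}.}
By Lemma \ref{Lstab}, it is enough to prove Theorem \ref{Th3}. Condition (\ref{NP}) is necessary: the first inequality in (\ref{ultra}) extends to $\bS$ by weak continuity in each variable, and for the triple $(\lambda y,y,y)$ it gives $|\lambda|\leq1$. Exchanging $y$ and $\lambda y$ gives $|\lambda|=1$. We turn to the main assertions.

\smallskip\emph{Ultrametricity.} By Lemmas \ref{Lcomm} and \ref{Lrigid},
$$
R_{l,m}=P_m\sigma^l\cdot P_l\sigma^m=\pm\|P_m\sigma^l\|^2,
$$
with the same sign as in Lemma \ref{Lrigid}. Let $A=H_{1\wedge2\wedge3}$. Then $P_A\sigma^i=\eps_ix$ for $i\leq3$, for some vector $x$ and signs $\eps_i$. By Lemma \ref{Lnest}, $P_A\sigma^1$ is equal to $P_2\sigma^1$ or to $P_3\sigma^1$, and its norm exceeds neither of theirs. Therefore,
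\begin{equation}\label{min}
\min(|R_{1,2}|,|R_{1,3}|)=\|x\|^2=\|P_A\sigma^2\|^2\leq\|P_3\sigma^2\|^2=|R_{2,3}|.
\end{equation}
If $x\neq0$, then $R_{i,j}$ has the sign $\eps_i\eps_j$. This proves (\ref{ultra}).

\smallskip\emph{Positivity.} Suppose that $\xi$ contains an odd degree $j$ and that $R_{l,m}<0$, so that $x=P_m\sigma^l=-P_l\sigma^m\neq0$. Fix $n$ and let $x_n=P_nx$. By Lemma \ref{Lrigid}, $x_n\cdot\sigma^k=\pm\|P_kx_n\|^2$ for every $k$. Hence $h_n=(x_n\cdot\eta)^j$ attains its maximum over $\Sigma$ at $\sigma^l$ and its minimum at $\sigma^m$. By Lemma \ref{Lbasic}(a), $V_l\cdot h_n\geq0\geq V_m\cdot h_n$. Both sides are equal to $V_n\cdot h_n=V_n\cdot(x\cdot\eta)^j$, which must therefore vanish. By Lemma \ref{Lbasic}(b), $(x\cdot\eta)^j$ is constant on $\Sigma$. But it has opposite signs at $\sigma^l$ and $\sigma^m$, a contradiction.

\smallskip\emph{Invariance.} In the notation of (\ref{min}), $P_1\sigma^2\cdot\sigma^3=\eps_2\eps_3\|x\|^2$. Either $p$ is even or all overlaps are nonnegative, so by weak continuity
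$$
(P_1y\cdot\eta)^p=\min(|\sigma^1\cdot y|,|\sigma^1\cdot\eta|)^p\qquad\mbox{for }y,\eta\in\bS.
$$
Let $\mathcal Q=\{|\sigma^1\cdot y|:y\in\bS\}$, a compact set. The constants and the functions $r\mapsto\min(q,r)^p$, $q\in\mathcal Q$, span the piecewise linear functions of $r^p$ with knots at $q^p$, and these are dense in $C(\mathcal Q)$. Thus, for continuous $\psi$ and $\eps>0$, the set of $h\in P_1\FF$ such that $h(\eta)-\psi(|\sigma^1\cdot\eta|)$ has oscillation at most $\eps$ on $\Sigma$ is not empty. It is closed and convex, and its element $h$ of minimal norm is $\{1\}$-ancient.

Let $\A_n=\bigcap_T\F_T^{\{1,\ldots,n\}}$, and let $\e[\,\cdot\,|\A_n]$ refer to the joint law of the chain and the replicas. By (\ref{defV}) and Lemma \ref{LV}(a), after restricting to the events $\{\|h\|\leq k\}\in\A_1$,
$$
\sum_{l\leq n}h(\sigma^l)-n\,\e[h(\sigma^{n+1})|\A_n]=V_{\{1,\ldots,n\}}\cdot h=V_1\cdot h=h(\sigma^1)-\e[h(\sigma^{n+1})|\A_1].
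$$
Define $\mu_{\sigma^1}$ as the conditional law of $|R_{1,2}|$ given $\A_1$, and $\mu_{\sigma^l}$ as the same function of $\sigma^l$. Letting $\eps\to0$, we find that the conditional law of $|R_{1,n+1}|$ given $\A_n$ is
\begin{equation}\label{genGG}
\frac1n\,\mu_{\sigma^1}+\frac1n\sum_{l=2}^n\delta_{|R_{1,l}|}.
\end{equation}
We finish as in \cite{P11}. Replace each $f_l$ by $tf_l$. The right hand side of (\ref{main}) is then real analytic in $t$, and its $k$th derivative at zero is $\e\la\Phi M_n\cdots M_{n+k-1}\ra$, where
$$
M_m=\sum_{l\leq n}F_l(\sigma^l)+\sum_{n<l\leq m}F(\sigma^l)-mF(\sigma^{m+1}).
$$
The variable $M_m$ is $\A_{m+1}$-measurable, and $\e[M_m|\A_m]=0$ by (\ref{genGG}), applied to each of the first $n$ replicas. All the derivatives vanish, which proves (\ref{main}).
\qed

\medskip
By (\ref{genGG}) with $n=2$,
$$
2\,\e\la\psi(|R_{1,2}|)\psi(|R_{1,3}|)\ra=\e\Bigl\la\Bigl(\int\psi\,d\mu_{\sigma^1}\Bigr)^2\Bigr\ra+\int\psi^2\,d\mu.
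$$
If (\ref{GG}) holds for $\psi(|\cdot|)$, a comparison shows that $\int\psi\,d\mu_{\sigma^1}$ has zero variance. In particular, $\mu_\sigma=\mu$ under the full identities, as stated in the introduction.

\section{Applications.}\label{Sec4}

\textbf{Proof of Theorem \ref{Th4}(a).}
Take any $\xi$, any sequence $c\to\infty$ and any measures $\nu=\nu_c$. We will show that, along a subsequence, the overlaps converge to those of a stable measure. Since $U$ is bounded and continuous, (a) then follows from Theorem \ref{Th3}.

Let $E(\sigma)=\Ham(\sigma)/c$. Shifting $\Ham$ by $\lambda\xi(\sigma\cdot\,)$ changes the Gibbs density by a factor of at most $e^{2|\lambda|\xi(1)}$, so the Cameron-Martin formula gives
\begin{equation}\label{mom}
\e\la e^{\lambda E(\sigma)}\ra_{c,\nu}\leq\exp\Bigl(2|\lambda|\xi(1)+\frac{\lambda^2\xi(1)}{2c}\Bigr).
\end{equation}
Along a subsequence, the array of all $R_{l,l'}$, including the diagonal, and all $E_l=E(\sigma^l)$ converges in law, and $|E_l|\leq2\xi(1)$ in the limit.

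We use the Dovbysh-Sudakov theorem (see \cite{Pbook}): a weakly exchangeable positive semidefinite array has the law of $(\sigma^l\cdot\sigma^{l'}+d_lI(l=l'))$, where the pairs $(\sigma^l,d_l)$ are i.i.d.\ from a random measure on $H\times[0,\infty)$. Apply it after replacing the diagonal by an injective Borel function of $(R_{l,l},E_l)$ with values in $[1,2]$. We obtain conditionally i.i.d.\ triples $(\sigma^l,R_{l,l},E_l)$ with $R_{l,l'}=\sigma^l\cdot\sigma^{l'}$ for $l\neq l'$. The same theorem for the original array shows that $R_{l,l}\geq\|\sigma^l\|^2$. Let $G$ be the conditional law of $\sigma^l$ with the label $w=(E_l-\xi(R_{l,l}))/2$.

The process $\sqrt{1-1/c}\,\Ham+g$ has the same law as $\Ham$. Its Gibbs measure is obtained from that of $\Ham$ by the change of density $\exp(g-\theta_cE)$, where $\theta_c=c(1-\sqrt{1-1/c})\to1/2$, and the values of $E$ change by $o(1)$ in probability. To pass to the limit we use the standard resampling argument (compare with the continuity theorem in \cite{ACh}). Draw $M$ replicas from the original measure, and draw $n$ points among them with weights $\exp(g-\theta_cE)$. By (\ref{mom}), the weights are bounded in $L^2$, and by Jensen's inequality their Gibbs average is bounded below in probability. Hence, as $M\to\infty$, the law of these points approximates that of $n$ replicas from the new measure, uniformly in $c$. For fixed $M$, the law of the outcome depends continuously on the finite array, so we can let $c\to\infty$ and then $M\to\infty$.

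In the limit, the field at the $l$th replica is $g(\sigma^l)$ plus an independent Gaussian variable of variance $\xi(R_{l,l})-\xi(\|\sigma^l\|^2)$. This variable averages out and leaves exactly the density (\ref{tilt}). Thus $G$ is stable.
\qed

\pf{Proof of Theorem \ref{Th4}(b).}
If $\xi$ is linear, the spins are independent and the overlaps converge to a nonnegative constant. If $\xi$ is not a monomial, we use (a). It remains to consider $\xi(x)=\beta^2x^p$ with $p\geq2$ and to verify (\ref{NP}) for every limit $G$ constructed above. We will use the sites with a large cavity field. Large cavity fields also play a role, in a different way, in \cite{AL}.

Write $\Ham(\sigma)=\Ham_i(\sigma)+\sigma_iz_i(\sigma)$, where $\Ham_i$ and $z_i$ do not depend on $\sigma_i$. These two processes are independent, and $\e z_i(\rho)z_i(\sigma)=\xi'(R)+O(1/N)$, where $R$ is the overlap of $\rho$ and $\sigma$. Let $\chi(x)=\min(1,(x-K)_+)$. For two replicas $\rho,\sigma$, put
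$$
u=\frac1N\sum_i\chi(z_i(\rho)),\qquad u'=\frac1N\sum_i\chi(z_i(\rho))\sigma_i,\qquad s=\mathrm{sign}(R)^{p-1}.
$$
We claim that for all $q,\eps\in(0,1)$ there are $K,\delta>0$ such that, with probability tending to one,
\begin{equation}\label{cav}
u\geq\delta,\qquad\mbox{and}\qquad su'\geq(1-\eps)u\ \mbox{ if }|R|>q.
\end{equation}
Let $\mathcal G$ be generated by $\Ham_1$ and $(\rho_i,\sigma_i)_{i\geq2}$. Given $\mathcal G$, the law of $z=z_1$ is its Gaussian law reweighted by
$$
\frac{\cosh(z(\rho)+h_0)\cosh(z(\sigma)+h_0)}{\la\cosh(z+h_0)\ra_*^2},
$$
where $\la\cdot\ra_*$ is the Gibbs average for $\Ham_1+h_0\sum_{i\geq2}\sigma_i$. Given also $z$, the spin $\sigma_1$ has mean $\tanh(z(\sigma)+h_0)$. The logarithm of the weight is $C$-Lipschitz in the Cameron-Martin directions, with $C$ independent of $N$. Write
$$
z(\rho)=c_1\gamma_1,\qquad z(\sigma)=(R^{p-1}+O(1/N))\,z(\rho)+c_2\gamma_2,
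$$
where $\gamma_1,\gamma_2$ are orthonormal Gaussian coordinates of $z$, $c_1^2\to\xi'(1)$ and $c_2$ is bounded. Given all the other coordinates, each $\gamma_i$ has a density proportional to $\exp(-x^2/2+L(x))$ with a $C$-Lipschitz function $L$. Hence $\gamma_2$ is uniformly tight given $\gamma_1$, and $\gamma_1$ exceeds any fixed level with probability bounded away from zero. For large $K$ and some $\delta>0$ it follows that, for large $N$,
$$
\e[\chi(z(\rho))|\mathcal G]\geq2\delta,\qquad\e[s\sigma_1\chi(z(\rho))|\mathcal G]\geq(1-\eps/2)\,\e[\chi(z(\rho))|\mathcal G],
$$
where the second inequality holds if the overlap on the sites $i\geq2$ exceeds $q/2$ in absolute value.

The normalized weight is bounded in $L^2$, and for $i\geq2$ the part of $z_i(\rho)$ that depends on $z$ has variance $O(1/N)$. So $(u,u',R)$ differs from a $\mathcal G$-measurable vector by $O(N^{-1/2})$ in $L^1$. By the symmetry between sites, for any bounded Lipschitz $f=f(u,u',R)\geq0$,
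$$
\e\la fu\ra\geq2\delta\,\e\la f\ra-o(1),\qquad\e\la fsu'\ra\geq(1-\eps/2)\,\e\la fu\ra-o(1),
$$
where for the second inequality we assume that $f=0$ for $|R|\leq q/2$. Under any limit law of $(u,u',R)$ we therefore have $u\geq2\delta$, and $su'\geq(1-\eps/2)u$ when $|R|>q/2$. This implies (\ref{cav}).

Suppose that (\ref{NP}) fails with positive probability. Then, for some $q,\alpha\in(0,1)$, with positive probability there are $y,\lambda y\in\bS$ and $\rho\in\Sigma$ with $1+\alpha\leq|\lambda|\leq1/\alpha$ and $|\rho\cdot y|>q$. Choose $\eps$ with $(1+\alpha)(1-\eps)\geq1+\alpha/2$. Given $r$, choose successively $\sigma^1,\ldots,\sigma^r\in\Sigma$ weakly close to $y$ and $\tau^1,\ldots,\tau^r\in\Sigma$ weakly close to $\lambda y$. We can arrange that the overlaps between distinct points among these differ by less than $1/r$ from the scalar products of their targets, and that all $\rho\cdot\sigma^j$ have the same sign and exceed $q$ in absolute value.

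These are open conditions on the off-diagonal overlaps. Hence, along our subsequence, $2r+1$ replicas of the $N$-spin system satisfy them, for some values of $\lambda$ and $\|y\|$, with probability bounded away from zero. On this event the averages $\bar\sigma=r^{-1}\sum_j\sigma^j$ and $\bar\tau=r^{-1}\sum_j\tau^j$ satisfy
$$
\frac1N\sum_i(\lambda\bar\sigma_i-\bar\tau_i)^2\leq\frac{C_\alpha}r.
$$
By (\ref{cav}), $|\bar\tau_i|\leq1$ and the Cauchy-Schwarz inequality,
$$
\frac{\alpha u}2\leq\Bigl|\frac1N\sum_i\chi(z_i(\rho))(\lambda\bar\sigma_i-\bar\tau_i)\Bigr|\leq\Bigl(\frac{uC_\alpha}r\Bigr)^{1/2}.
$$
Thus $\alpha^2\delta/4\leq C_\alpha/r$, which is false for large $r$.
\qed

\pf{Proof of Theorem \ref{Th2}.}
By a Poisson process of index $\zeta$ we mean one with intensity $x^{-1-\zeta}dx$ on $(0,\infty)$.

(a) Let $a_1=1/3$, $a_2=1/2$, $r_k=a_k^{1/p}$ and $\zeta=1/10$. Let $\zeta_1=21/40$ and $\zeta_2=3/5$, so that
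\begin{equation}\label{param}
\zeta a_k+\zeta_k(1-a_k^2)=\frac12\qquad\mbox{and}\qquad\frac{\zeta}{a_k}<\zeta_k<1\qquad\mbox{for }k=1,2.
\end{equation}
Take a Poisson process $(u_i)$ of index $\zeta$ and, for each $i$ and $k$, an independent Poisson process $(u_{ikj})_j$ of index $\zeta_k$. With orthonormal vectors $e_i$ and $e_{ikj}$, let $G$ give to the point
$$
\sigma_{ikj}=r_ke_i+\sqrt{1-r_k^2}\,e_{ikj}
$$
a mass proportional to $u_i^{a_k}u_{ikj}$. The total weight is finite, because $(u_i^{a_k})$ is a Poisson process of index $\zeta/a_k<1$ up to scaling, and $\sum_ju_{ikj}$ has a finite moment of order $\zeta/a_k<\zeta_k$.

For $\xi(x)=x^p$ and $\sigma=\sigma_{ikj}$, passing from $G$ to $G^{t,\sigma}$ amounts to multiplying $u_i$ by $e^{ta_k}$ and $u_{ikj}$ by $e^{t(1-a_k^2)}$. Write both sides of (\ref{one}) by the Mecke formula as integrals over these two variables, and rescale them. The weight of $\sigma$ produces the factor $e^{-t}$, and the two intensities produce $e^{t\zeta a_k+t\zeta_k(1-a_k^2)}$. By (\ref{param}), (\ref{one}) holds with $\kappa=1/2$, and so (\ref{GG}) holds for $\psi(x)=x^p$. However, the triple $\sigma_{121},\sigma_{111},\sigma_{112}$ has positive probability and has overlaps $R_{1,2}=R_{1,3}=r_1r_2>r_1^2=R_{2,3}$.

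(b) Choose $0<r_1<r_2\leq1$ and $\zeta_1,\zeta_2\in(0,1)$ such that $\kappa=\xi(r_k^2)(1-\zeta_k)$ does not depend on $k$. Let $G$ give to $r_ke_{kj}$ a mass proportional to $u_{kj}$, where $(u_{kj})_j$ are independent Poisson processes of indices $\zeta_k$. The same computation gives (\ref{one}), and hence (\ref{GG}) for $\psi=\xi$. If (\ref{main}) held with $\mu_\sigma=\mu$, differentiation would give (\ref{GG}) for all $\psi$. By Theorem 2 in \cite{P10}, $G$ would then be concentrated on one sphere, which it is not.
\qed

\medskip
By the proof of Lemma \ref{Lstab}, the overlaps of the measure in (a) keep their law under the change of density $e^{\Ham}$ for every $c$. Taking for $\nu$ a suitable realization of this measure shows that Theorem \ref{Th4}(a) fails for every monomial.

\begin{thebibliography}{99}

\bibitem{AC} Aizenman, M., Contucci, P. (1998) On the stability of the quenched state in mean-field spin-glass models. \emph{J. Stat. Phys.} 92, 765--783.

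\bibitem{Arg} Arguin, L.-P. (2008) Competing particle systems and the Ghirlanda-Guerra identities. \emph{Electron. J. Probab.} 13, 2101--2117.

\bibitem{AA} Arguin, L.-P., Aizenman, M. (2009) On the structure of quasi-stationary competing particle systems. \emph{Ann. Probab.} 37, 1080--1113.

\bibitem{ACh} Arguin, L.-P., Chatterjee, S. Random overlap structures: properties and applications to spin glasses. arXiv:1011.1823.

\bibitem{AL} Aronow, P. M., Lopatto, P. (2026) Overlap structure of mixed even $p$-spin models. arXiv:2609.17442.

\bibitem{BK} Bolthausen, E., Kistler, N. (2009) On a nonhierarchical version of the generalized random energy model, II: Ultrametricity. \emph{Stochastic Process. Appl.} 119, 2357--2386.

\bibitem{CP} Chen, W.-K., Panchenko, D. (2013) An approach to chaos in some mixed $p$-spin models. \emph{Probab. Theory Related Fields} 157, 389--404.

\bibitem{GG} Ghirlanda, S., Guerra, F. (1998) General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. \emph{J. Phys. A} 31, 9149--9155.

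\bibitem{P10} Panchenko, D. (2010) A connection between the Ghirlanda-Guerra identities and ultrametricity. \emph{Ann. Probab.} 38, 327--347.

\bibitem{Pmixed} Panchenko, D. (2010) The Ghirlanda-Guerra identities for mixed $p$-spin model. \emph{C. R. Math. Acad. Sci. Paris} 348, 189--192.

\bibitem{P11} Panchenko, D. (2011) A new representation of the Ghirlanda-Guerra identities with applications. arXiv preprint.

\bibitem{P13} Panchenko, D. (2013) The Parisi ultrametricity conjecture. \emph{Ann. of Math.} 177, 383--393.

\bibitem{Pbook} Panchenko, D. (2013) \emph{The Sherrington-Kirkpatrick Model.} Springer, New York.

\end{thebibliography}

\end{document}
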